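\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\SSS}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

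\title[Vector fields on Fano manifolds]{Vector fields on Fano manifolds,
leafwise geometry\\ and two conjectures of Hwang and Mok}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hwang and Mok conjectured that on a Fano manifold of Picard number one and dimension $n$, no nonzero vector field vanishes to order three at a general point, and that the automorphism group has dimension at most $n^2+2n$.

We prove both statements for every projective manifold on which the minimal rational curves through a general point span the tangent space. This removes the irreducibility, smoothness and linear normality assumptions from the known results. Under the same hypothesis, the vector fields with a double zero at a general point form a space of dimension at most $n$, with equality exactly for compact Hermitian symmetric spaces. The proof uses the geometry of the leaves of a foliation that any violation of the bounds would produce.

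Without the spanning hypothesis, both conjectures are false. For each $k\geq 3$, a Fano manifold of Picard number one and dimension $k(2k+3)$ found by Pasquier carries vector fields that vanish to order $k$ at a general point. For $k\geq 7$ it also violates the dimension bound.
\end{abstract}

\maketitle

\section{Introduction}\label{1}

A holomorphic vector field on a projective manifold may vanish to high order at a general point. For example, each section of a line bundle $L$ acts on $\PP(\mathcal O\oplus L)$ by translation along the fibers, and the resulting vector field has the same orders of vanishing as the section. The compact Hermitian symmetric spaces behave very differently. They are the homogeneous models of AHS-structures, see \cite{KN} and \cite{book}, and their vector fields form a graded Lie algebra $\fg_{-1}\oplus\fg_0\oplus\fg_1$. The three summands record the value, the linear part and the quadratic part at a point. In dimension $n$, their dimensions are at most $n$, $n^2$ and $n$.

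In their work \cite{HM} on deformation rigidity, Hwang and Mok proposed that these bounds hold on every Fano manifold $X$ of Picard number one. Their first conjecture says that no nonzero vector field on $X$ vanishes to order at least three at a general point. The second one says that $\dim\Aut(X)\leq n^2+2n$, where $n=\dim X$, with equality only for $\PP^n$.

For arbitrary $X$ of this type, Hwang \cite{Hwang} had bounded the order of vanishing by $n$. The conjectured bounds were obtained under assumptions on the variety of minimal rational tangents $\mathcal C_x\subset\PP(T_xX)$ at a general point. The first conjecture is proved in \cite{HM} if $\mathcal C_x$ is irreducible, smooth and linearly non-degenerate, and the second one if in addition $\mathcal C_x$ is linearly normal. The finer classification results of Fu and Hwang \cite{FH} and of Fu, Ou and Xie \cite{FOX} also concern irreducible, smooth and non-degenerate varieties. However, $\mathcal C_x$ may be reducible, as for cubic threefolds, and it may be singular, see \cite{CD} and \cite{HK}.

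\medskip

In this article we decide both conjectures and show that non-degeneracy is the one assumption that cannot be dropped. Theorem \ref{thm2.6} proves both bounds whenever the tangents to minimal rational curves span $T_xX$. The Picard number is arbitrary here, and several families of curves may be used together. The theorem also characterizes the Hermitian symmetric spaces as the manifolds in this class with the largest number of double zeros at a general point.

Our setting resembles that of the article \cite{CW} of \v Cap and Wasilewicz on \textit{partial} Cartan geometries, which live only on the leaves of a foliation. Such a geometry is rigid along the leaves, while the transversal variables enter as parameters. We show that a violation of the bounds always produces a foliation by orbits of a unipotent group. Its leaves carry distinguished curves. For an abelian group, these are geodesics of a flat partial affine connection. We then degenerate two different minimal rational curves to the \textit{same} distinguished curve. This allows us to argue on the space of curves, which is smooth, instead of on $\mathcal C_x$.

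In Section \ref{3}, the transversal parameters are used to disprove both conjectures. We consider one series of the horospherical varieties classified by Pasquier \cite{Pasquier}. Off a subset of large codimension, they are foliated by affine planes. Theorem \ref{thm3.2} computes the orders of vanishing of the translations along these planes. It shows that the first conjecture fails in dimension $27$, that there is no bound independent of the dimension, and that the second conjecture fails in dimension $119$. The manifolds and their automorphism groups are due to Pasquier, and the failure of the dimension bound can be read off from his description. We have not found this consequence in the literature.

\section{Double zeros and minimal rational curves}\label{2}

\subsection{Orders of vanishing}\label{2.1}
Let $X$ be a connected complex projective manifold of dimension $n\geq 1$. A property holds at a \textit{general} (respectively \textit{very general}) point if it holds outside a finite (respectively countable) union of proper subvarieties.

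Let $G$ be the maximal connected linear algebraic subgroup of $\Aut(X)$. We view its Lie algebra $\fg$ as an algebra of vector fields, and we denote by $\fu\subset\fg$ the Lie algebra of the unipotent radical. The stabilizer of a point in $\Aut^0(X)$ acts faithfully on some jet space, so it is linear. Hence every vector field that has a zero lies in $\fg$. We fix a $G$-equivariant embedding $X\subset\PP(W)$ for a representation $W$ of $G$. Elements of $\fu$ act on $W$ by nilpotent maps. Thus an element of $\fu$ vanishes at $y\in X$ if and only if it annihilates the corresponding line in $W$.

For a subspace $\fa\subset\fg$, let $\fa^k_x$ be the space of those elements of $\fa$ that vanish to order at least $k$ at $x$. On a dense Zariski open set, these spaces form a holomorphic vector bundle, so their generic dimensions may be computed at a very general point. We have $[\fg^2_x,\fg^k_x]\subset\fg^{k+1}_x$ and $[\fg^1_x,\fg^k_x]\subset\fg^k_x$ for $k\geq 0$. The kernel of the linear isotropy representation at $x$ is unipotent, so $\fg^2_x$ consists of nilpotent elements.

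The second derivative at $x$ of $\xi\in\fg^2_x$ is a well defined symmetric bilinear map $B_\xi:T_xX\times T_xX\to T_xX$. If $\eta\in\fg$ has the value $u$ at $x$, then $[\xi,\eta]$ vanishes at $x$, and its linear part is $B_\xi(u,\cdot)$ up to sign.

We will use the standard device of moving the zero. Work in local coordinates, and let $z\mapsto\xi(z)\in\fa^k_z$ be a holomorphic map with values in $\fa$. Differentiating the Taylor expansion with respect to $z$ in a direction $u$ shows that $\partial_u\xi(z)\in\fa^{k-1}_z$. Its derivative of order $k-1$ at $z$ is obtained by inserting $-u$ into the $k$th derivative of $\xi(z)$. For $k=2$ and $B=B_{\xi(z)}$, this gives
\begin{equation}\label{move}
\begin{gathered}
\partial_u\xi(z)\text{ has linear part }-B(u,\cdot)\text{ at }z,\\
\partial_u\partial_v\xi(z)\text{ has value }B(u,v)\text{ at }z.
\end{gathered}
\end{equation}

Finally, for very general $x$, every non-constant map $f:\PP^1\to X$ whose image contains $x$ is \textit{free}, i.e.\ $f^*TX$ is globally generated, see II.3.11 of \cite{Kollar}. In particular, $\deg f^*TX\geq 2$.

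\subsection{The trace of the second derivative}\label{2.2}
For an AHS-structure, the space $\fg_1$ is identified with the cotangent space by a trace. On any $X$, we can define
$$
\lambda:\fg^2_x\to T^*_xX,\qquad \lambda(\xi)(u):=\tr B_\xi(u,\cdot).
$$
Bounding $\fg^2_x$ by embedding it into $T_x^*X$ is also the strategy of \cite{HM}. We first show that only the unipotent radical can prevent $\lambda$ from being injective.

\begin{prop}\label{prop2.2}
For very general $x\in X$, the kernel of $\lambda$ is contained in $\fu^2_x$.
\end{prop}
\begin{proof}
Suppose that $\xi\in\ker(\lambda)$ does not lie in $\fu$. Using a Levi decomposition, write $\xi=e+\nu$ with $\nu\in\fu$ and a nonzero nilpotent element $e$ of the Levi factor. Complete $e$ to an $\mathfrak{sl}_2$-triple $(e,h,f)$.

We first arrange that $[f,\nu]=0$, by Kostant's slice argument. Let $\fu=\fu_1\supset\fu_2\supset\cdots$ be the lower central series. Representation theory of $\mathfrak{sl}_2$ gives $\fu_j=[e,\fu_j]\oplus(\fu_j\cap\ker\ad f)$. If $\nu\in\ker(\ad f)+\fu_j$, then we can thus choose $a\in\fu_j$ such that $\nu+[a,e]\in\ker(\ad f)$. Since $\Ad(\exp a)\xi\equiv\xi+[a,e]$ modulo $\fu_{j+1}$, conjugation improves $j$ to $j+1$. After finitely many steps, $\xi$ has been conjugated into $e+(\fu\cap\ker\ad f)$. Conjugating the triple instead of $\xi$, we get $[f,\nu]=0$.

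Now $h=[\xi,f]$ vanishes at $x$, so $\ad(h)$ preserves $\ker(\lambda)$ by naturality. The element $\nu$ is a sum of eigenvectors of $\ad(h)$ with eigenvalues $\leq 0$, while $e$ has eigenvalue $2$. Therefore $e\in\ker(\lambda)$.

If $f$ vanished at $x$, then the nonzero semisimple element $h=[e,f]$ would lie in $\fg^2_x$, which is impossible. Hence the orbit of $x$ under the corresponding action of $SL(2,\C)$ is a copy of $\PP^1$. The restriction of $\La^nTX$ to this curve is a homogeneous line bundle. Up to sign, its degree is the trace of the linear part of $h$ at $x$. Since $h=[e,f]$, this trace equals $\pm\lambda(e)(f(x))=0$. This contradicts freeness of the curve.
\end{proof}

\subsection{The foliation defined by a double zero}\label{2.3}
From here to the end of \S\ref{2.5}, we assume that $\fu^2_x\neq 0$ for general $x$. Choose a subalgebra $\fa\subset\fu$ of minimal dimension such that $\fa^2_x\neq 0$ for general $x$. The orbits of the group $\exp(\fa)$ foliate a dense open subset of $X$.

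Since $\fa$ is nilpotent, there is a hyperplane in $\fa$ that contains $[\fa,\fa]$, and this hyperplane is a subalgebra. Minimality therefore implies that for general $z$ we have
\begin{equation}\label{minimal}
\dim\fa^2_z=1,\qquad [\fa,\fa]^2_z=0.
\end{equation}
Choose a coordinate ball $\Omega\subset X$ on which this holds, a holomorphic generator $z\mapsto\xi(z)$ of $\fa^2_z$, and a holomorphic lift $y\mapsto\hat y\in W\setminus\{0\}$ of the embedding. If the generic order of $\xi(z)$ at $z$ were $k\geq 3$, then some $\partial_u\xi(z)$ would have order exactly $k-1\geq 2$, contradicting \eqref{minimal}. After shrinking $\Omega$, we may thus assume that $B_{\xi(z)}\neq 0$ for all $z\in\Omega$, and also that $\ad\xi(z):\fa\to\fa$ has constant rank.

For $z\in\Omega$ and $\xi=\xi(z)$, we define
$$
\begin{gathered}
\ff_{-2}:=\C\xi,\qquad
\ff_{-1}:=\C\xi+\{\partial_u\xi:u\in\C^n\}+[\xi,\fa],\\
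\ff_0:=\{a\in\fa:[\xi,a]=0\},
\end{gathered}
$$
and we put $\ff_j:=0$ for $j<-2$ and $\ff_j:=\fa$ for $j>0$. The following lemma shows that $\xi$ is a sandwich element in the sense of Kostrikin \cite{Kostrikin}, and its proof uses the basic identities for such elements.

\begin{lemma}\label{lem2.3}
At each point $z\in\Omega$, the following hold.

(1) The element $\xi$ commutes with all its first and second derivatives, and $\ad(\xi)^2=0$ on $\fa$. The map $B=B_\xi$ satisfies $B(B(u,v),\cdot)=0$ for all $u,v$.

(2) The spaces $\ff_j$ form an increasing filtration with $[\ff_i,\ff_j]\subset\ff_{i+j}$. The derivatives of $\xi$ of order $i$ lie in $\ff_{i-2}$, and $\ff_{-1}$ annihilates $\hat z$.
\end{lemma}
\begin{proof}
(1) We have $[\xi,\fa^1_z]\subset[\fa,\fa]^2_z=0$. Both $\partial_v\xi$ and $[\xi,\fa]$ lie in $\fa^1_z$, so $[\xi,\partial_v\xi]=0$ and $\ad(\xi)^2=0$ throughout $\Omega$. Differentiating the first identity gives
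$$
[\partial_u\xi,\partial_v\xi]+[\xi,\partial_u\partial_v\xi]=0.
$$
The first summand is skew in $u,v$ and the second one is symmetric, so both vanish. By \eqref{move}, the linear part of the second summand is $\pm B(B(u,v),\cdot)$.

(2) We have just seen that $\ff_{-1}\subset\fa^1_z\subset\ff_0$. Together with (1), this leaves only the brackets to be checked. Let $\zeta=\partial_u\xi$ and $a,b\in\fa$. Differentiating $\ad(\xi)^2=0$ and using $[\xi,\zeta]=0$ gives the first of the identities
\begin{equation}\label{sandwich}
[\xi,[\zeta,a]]=[\zeta,[\xi,a]]=0,\qquad [[\xi,a],[\xi,b]]=0.
\end{equation}
The second one follows by expanding $\ad(\xi)^2[a,b]=0$. From \eqref{sandwich} and the proof of (1), we get $[\ff_{-1},\ff_{-1}]=0$ and $[\ff_{-1},\fa]\subset\ff_0$.

Next, let $b\in\ff_0$. Then $[[\xi,a],b]=[\xi,[a,b]]\in\ff_{-1}$. By the constant rank assumption, $b$ extends to a local holomorphic family that commutes with the family $\xi$. Differentiating this relation gives $[\zeta,b]=-[\xi,\partial_ub]\in\ff_{-1}$. Thus $[\ff_{-1},\ff_0]\subset\ff_{-1}$. The remaining inclusions are immediate from the definitions.
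\end{proof}

\subsection{Distinguished curves in the leaves}\label{2.4}
The flow of $\partial_\be\xi(x)$ fixes $x$ and shears the curves through $x$ towards the leaf. The key fact is that the limit is symmetric in $\be$ and the initial direction of the curve.

\begin{prop}\label{prop2.4}
Let $x\in\Omega$ and $B=B_{\xi(x)}$. Let $c,\tilde c:(\C,0)\to(X,x)$ be holomorphic germs along which the vector field $\xi(x)$ vanishes, and put $\al=c'(0)$ and $\be=\tilde c'(0)$. For $\ep\neq 0$, define
$$
\begin{aligned}
g_\ep(\si)&:=\exp(\ep^{-1}\partial_\be\xi(x))\cdot c(\ep\si),\\
\tilde g_\ep(\si)&:=\exp(\ep^{-1}\partial_\al\xi(x))\cdot\tilde c(\ep\si).
\end{aligned}
$$
As $\ep\to 0$, both families converge to the same limit, uniformly near $\si=0$. Moreover,
\begin{equation}\label{tangents}
g_\ep'(0)=\ep\al-B(\al,\be),\qquad \tilde g_\ep'(0)=\ep\be-B(\al,\be).
\end{equation}
\end{prop}
\begin{proof}
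We view elements of $\fa$ as endomorphisms of $W$, and we center the coordinates at $x$.

\textbf{Step 1: The map $(z,y)\mapsto\xi(z)^k\hat y$ vanishes to order at least $2k$ along the diagonal}: Consider a product $a_1\cdots a_r$ with $a_i\in\ff_{j_i}$ and $\sum j_i<0$, where the filtration is taken at $y$. We claim that it annihilates $\hat y$. Some factor lies in $\ff_{-1}$, and we move it to the right end, where it annihilates $\hat y$. By Lemma \ref{lem2.3}, the commutators that arise give shorter products with the same sum of indices. So the claim follows by induction on $r$.

Any derivative of $z\mapsto\xi(z)^k$ of order less than $2k$, evaluated at $z=y$, is a sum of such products. This proves the assertion. Hence there is a homogeneous $W$-valued polynomial $P_k$ of degree $2k$, possibly zero, such that the Taylor expansion at $(0,0)$ reads
\begin{equation}\label{Pk}
\xi(z)^k\hat y=P_k(z-y)+(\text{terms of total degree}>2k).
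\end{equation}
Let $p_k$ be the coefficient of $s^kt^k$ in $P_k(t\be-s\al)$. Since $P_k$ is even, $p_k$ does not change if $\al$ and $\be$ are exchanged.

\textbf{Step 2: Compute the powers of $\partial_\be\xi(x)$ along $c$}: Write $\xi(t\be)=\sum_it^i\xi_i$, so $\xi_0=\xi(x)$ and $\xi_1=\partial_\be\xi(x)$. Let $\hat c(s)$ be the lift of $c(s)$. By assumption, $\xi_0\hat c(s)=0$. The coefficient of $t^k$ in $\xi(t\be)^k$ is the sum of all products $\xi_{i_1}\cdots\xi_{i_k}$ with $i_1+\dots+i_k=k$. We claim that each of them, except for $\xi_1^k$, annihilates $\hat c(s)$.

Suppose that such a product has $r$ factors $\xi_0$, and $q$ factors of index at least three. The condition on the indices gives $r\geq 1$ and $r\geq 2q$, so $r>q$. Now move all factors $\xi_0$ to the right. By Lemma \ref{lem2.3}, $\xi_0$ commutes with $\xi_1$, with $\xi_2$, and with each $[\xi_0,\xi_i]$. Thus only the $q$ factors of index at least three can absorb a factor $\xi_0$ into a commutator, and each of them can do so only once. Since $r>q$, every resulting term ends with $\xi_0$, which proves the claim.

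Inserting $z=t\be$ and $y=c(s)=s\al+O(s^2)$ into \eqref{Pk} and taking the coefficient of $t^k$, we conclude that
$$
\xi_1^k\,\hat c(s)=s^kp_k+O(s^{k+1}).
$$

\textbf{Step 3: Pass to the limit}: Since $\xi_1$ is nilpotent, Step 2 gives
$$
\exp(\ep^{-1}\xi_1)\,\hat c(\ep\si)=\sum_{0\leq k<\dim W}\frac{\si^k}{k!}\,p_k+O(\ep),
$$
uniformly for bounded $\si$. As $p_0=\hat x\neq 0$, the maps $g_\ep$ converge near $\si=0$. The symmetry of the $p_k$ shows that the $\tilde g_\ep$ have the same limit.

By \eqref{move} and Lemma \ref{lem2.3}, the linear part of $\xi_1$ at $x$ is $-B(\be,\cdot)$, and this map has square zero. Thus $\exp(\ep^{-1}\xi_1)$ acts on $T_xX$ as $\operatorname{id}-\ep^{-1}B(\be,\cdot)$. This implies the first formula in \eqref{tangents}, and the second one follows in the same way.
\end{proof}

\begin{remark}\label{rem2.4}
A rational first integral of $\fa$ that is regular at $x$ is constant along the limit curve. So for general $x$, this curve starts out in the leaf through $x$. If $\fa$ is abelian, the leaves are affine spaces. They carry a flat partial Cartan geometry of affine type in the sense of \cite{CW}, and the limit is its geodesic with initial velocity $-B(\al,\be)$. The symmetry in $\al$ and $\be$ is then obvious. Lemma \ref{lem2.3} is what carries this symmetry over to the non-abelian case.
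\end{remark}

\subsection{Minimal rational curves}\label{2.5}
Let $x\in X$ be very general. We denote by $\mathcal H_x$ the space of maps $f:\PP^1\to X$ that are birational onto their image and satisfy $f(0)=x$. All these maps are free, so $\mathcal H_x$ is smooth by II.1.7 of \cite{Kollar}. The connected group $\Aut(\PP^1,0)$ acts on $\mathcal H_x$ by reparametrization. The following definition does not depend on the assumption made in \S\ref{2.3}.

\begin{definition}\label{def2.5}
A connected component $H$ of $\mathcal H_x$ is \textit{minimal} if the quotient $H/\Aut(\PP^1,0)$ is compact. We say that $X$ has \textit{spanning minimal rational tangents} if, for very general $x$, the vectors $f'(0)$ with $f$ in some minimal component span $T_xX$.
\end{definition}

For example, the curves of least degree through $x$ form minimal components. If the variety $\mathcal C_x$ of one family of minimal rational curves is linearly non-degenerate, then $X$ has spanning minimal rational tangents.

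By Mori's bend-and-break argument, a general member $f$ of a minimal component satisfies $f^*TX\cong\mathcal O(2)\oplus\mathcal O(1)^p\oplus\mathcal O^{n-1-p}$ for some $p$, see IV.2.9 of \cite{Kollar}. Such maps are called \textit{standard}.

\begin{lemma}\label{lem2.5}
Let $x\in\Omega$ and let $f\in\mathcal H_x$ be standard. Then the vector field $\xi=\xi(x)$ vanishes along $f$. In particular, $B_\xi(f'(0),f'(0))=0$.
\end{lemma}
\begin{proof}
Let $s$ be the affine coordinate on $\PP^1$. The sections of $f^*TX$ with a double zero at $0$ form a one-dimensional space. Thus $\xi\circ f=as^2f'$ for some $a\in\C$.

Write $f=[F]$ for a polynomial map $F:\C\to W\setminus\{0\}$ of degree $d\geq 1$. Then $\xi F=as^2F'+\varphi F$ for a polynomial $\varphi$. Comparing terms of degree greater than $d$ gives $\varphi=-ad\,s+b$ for some $b\in\C$. On the other hand, \eqref{Pk} for $k=1$ shows that $\xi F=O(s^2)$. Hence $\varphi=O(s^2)$, so $a=0$. The last statement follows by differentiating $\xi\circ f=0$ twice.
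\end{proof}

\subsection{The bounds in the spanning case}\label{2.6}
We can now prove that the bounds known for AHS-structures hold for all manifolds with spanning minimal rational tangents.

\begin{thm}\label{thm2.6}
Let $X$ be a projective manifold of dimension $n$ with spanning minimal rational tangents, and let $x\in X$ be a general point.

(1) No nonzero vector field on $X$ vanishes to order at least three at $x$.

(2) The vector fields that vanish to order at least two at $x$ form a space of dimension at most $n$. Equality holds if and only if $X$ is a Hermitian symmetric space of compact type.

(3) We have $\dim\Aut(X)\leq n^2+2n$, with equality if and only if $X\cong\PP^n$.
\end{thm}
\begin{proof}
The main point is that $\fu^2_x=0$ for general $x$. Assume that this fails. We use the notation of \S\ref{2.3}, choose a very general point $x\in\Omega$, and put $B=B_{\xi(x)}\neq 0$. Standard maps are dense in each minimal component, so their derivatives at $0$ span $T_xX$. Hence there are standard maps $c$ and $\tilde c$ in minimal components such that $\al=c'(0)$ and $\be=\tilde c'(0)$ satisfy
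$$
\ga:=B(\al,\be)\neq 0.
$$
By Lemma \ref{lem2.5}, Proposition \ref{prop2.4} applies to $c$ and $\tilde c$. The maps $g_\ep$ and $\tilde g_\ep$ are now defined on all of $\PP^1$.

\textbf{Step 1: Both families have the same limit in $\mathcal H_x$}: The map $g_\ep$ arises from $c$ by the action of connected groups, so it lies in the component $H$ of $c$. Take any sequence $\ep_j\to 0$. Since $H$ is minimal, after passing to a subsequence we can write $g_{\ep_j}=f_j\circ m_j$, where $m_j\in\Aut(\PP^1,0)$ and the $f_j$ converge in $H$.

Suppose that the $m_j$ have no convergent subsequence. Then some subsequence converges to a constant on the complement of one point, and so the same holds for the $g_{\ep_j}$. But by Proposition \ref{prop2.4}, their limit near $0$ has derivative $-\ga\neq 0$. Therefore a subsequence of the $g_{\ep_j}$ converges to some $g\in H$.

The germ of $g$ at $0$ is the limit from Proposition \ref{prop2.4}, so $g$ is independent of the sequence. Thus $g_\ep\to g$ in $\mathcal H_x$ as $\ep\to 0$. The same argument shows that $\tilde g_\ep$ converges in $\mathcal H_x$, and by Proposition \ref{prop2.4} its limit is the same map $g$. By the removable singularity theorem, $\ep\mapsto g_\ep$ and $\ep\mapsto\tilde g_\ep$ extend to holomorphic arcs in $H$ through $g$.

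\textbf{Step 2: Use smoothness of $H$ at the limit}: Consider the holomorphic map $\tau:H\to T_xX$ given by $\tau(f)=f'(0)$. By Lemma \ref{lem2.5} and density of standard maps, $B(\tau,\tau)=0$ on $H$. We have $\tau(g)=-\ga$, and $B(\ga,\cdot)=0$ by Lemma \ref{lem2.3}. Hence
$$
B\bigl(\tau(f)-\tau(g),\,\tau(f)-\tau(g)\bigr)=0\qquad\text{for all }f\in H.
$$
Since $H$ is smooth, we can take the quadratic term of this identity at $g$. It shows that $B(w,w)=0$ for all $w$ in the linear subspace $d\tau(T_gH)\subset T_xX$. By \eqref{tangents}, the two arcs from Step 1 show that this subspace contains both $\al$ and $\be$. Polarization gives $B(\al,\be)=0$, a contradiction. Thus $\fu^2_x=0$ for general $x$.

\textbf{Step 3: Deduce the inequalities}: Let $x$ be very general. By Proposition \ref{prop2.2}, $\lambda:\fg^2_x\to T^*_xX$ is injective. This shows that $\dim\fg^2_x\leq n$, and also that $\fg^3_x=0$, since $\fg^3_x\subset\ker(\lambda)$. The value and the linear part of a vector field at $x$ contribute at most $n+n^2$ further dimensions. So we have proved (1) and the inequalities in (2) and (3).

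\textbf{Step 4: The cases of equality}: Suppose that $\dim\fg^2_x=n$, so $\lambda$ is bijective for very general $x$. Let $\eta$ lie in the radical of $\fg$. For $\xi\in\fg^2_x$, the bracket $[\xi,\eta]$ lies in $\fu$, so its linear part at $x$ is nilpotent. Thus $\lambda(\xi)(\eta(x))=0$ for all such $\xi$, and hence $\eta(x)=0$. Since $x$ is very general, $\eta=0$. So $\fg$ is semisimple.

The adjoint action of $\fg^1_x$ preserves the filtration by the spaces $\fg^k_x$, and that of $\fg^2_x$ raises it. Hence $\fg^2_x\subset(\fg^1_x)^\perp$ with respect to the Killing form. The right hand side has dimension $\dim(G\cdot x)\leq n$. Therefore $G\cdot x$ is open and $\fg^2_x=(\fg^1_x)^\perp$.

The subalgebra $\fg^2_x$ consists of nilpotent elements, so it lies in the nilradical of a Borel subalgebra. Passing to orthogonal spaces, we see that $\fg^1_x$ contains this Borel subalgebra. Thus $\fg^1_x$ is parabolic, the orbit is compact, and $X=G/P$. The nilradical $\fg^2_x$ is abelian, because $[\fg^2_x,\fg^2_x]\subset\fg^3_x=0$. So $P$ comes from a $|1|$-grading, which means that $X$ is Hermitian symmetric of compact type. Conversely, on such a space the $n$-dimensional summand $\fg_1$ consists of vector fields with a double zero at the base point.

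Equality in (3) forces equality in (2), and it forces the linear isotropy algebra to be all of $\mathfrak{gl}(T_xX)$. Among compact Hermitian symmetric spaces, this happens only for $\PP^n$, which does attain the bound.
\end{proof}

\section{Counterexamples to the conjectures}\label{3}

By Proposition \ref{prop2.2}, a counterexample needs a large unipotent radical. The simplest source for this is a foliation by affine spaces, together with many translations along the leaves. In the example $\PP(\mathcal O\oplus L)$ from the introduction, the boundary of the foliated set is a divisor, which raises the Picard number. So we look for a vector bundle with many sections whose total space has a smooth compactification with small boundary.

\subsection{Pasquier's manifolds}\label{3.1}
Let $m\geq 3$, endow $V=\C^{2m+1}$ with a non-degenerate quadratic form, and let $\SSS$ be the spin representation, which has dimension $2^m$. Denote by $Y$ and $Z$ the varieties of isotropic subspaces of $V$ of dimension $m-1$ and $m$, respectively. Both are homogeneous of Picard number one, with
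$$
\dim Y=\tfrac12(m-1)(m+4),\qquad \dim Z=\tfrac12m(m+1).
$$

For an isotropic subspace $U$, let $S_U\subset\SSS$ be the space annihilated by Clifford multiplication with $U$. For $U'\in Z$, this is a line of pure spinors, and these lines embed $Z$ into $\PP(\SSS)$. For $U\in Y$, the space $S_U$ is the two-dimensional spin module of $U^\perp/U$. It is the union of the lines $S_{U'}$ with $U\subset U'\in Z$. The planes $S_U$ form a homogeneous vector bundle $S\to Y$. We embed $Y$ into $\PP(\La^{m-1}V)$ by the Pl\"ucker map.

\begin{definition}\label{def3.1}
The variety $X_m\subset\PP(\La^{m-1}V\oplus\SSS)$ is the union of the projective lines $\PP(\La^{m-1}U\oplus S_{U'})$ for all $U\in Y$ and $U'\in Z$ with $U\subset U'$.
\end{definition}

This is the horospherical variety of type $(B_m,\al_{m-1},\al_m)$ from \cite{Pasquier}. The following facts are due to Pasquier. We include the short proof, since we need the explicit description.

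\begin{prop}\label{prop3.1}
The variety $X_m$ is a Fano manifold of Picard number one and dimension $\frac12m(m+3)$. The subvariety $Z\subset X_m$ has codimension $m$, and its complement is the total space of the bundle $S^*\to Y$.
\end{prop}
\begin{proof}
As the image of a $\PP^1$-bundle over a flag manifold, $X_m$ is closed and irreducible. Projection to the first summand identifies $X_m\setminus Z$ with the vector bundle over $Y$ with fibers $\Hom(\La^{m-1}U,S_U)$. For $U'\in Z$, every element of $\La^{m-1}U'$ is decomposable. So projection to the second summand identifies $X_m\setminus Y$ with the vector bundle of rank $m$ over $Z$ with fibers $\Hom(S_{U'},\La^{m-1}U')$.

These two open sets cover $X_m$, which gives smoothness and the dimensions. Since $Z$ has codimension at least two, we get
$$
\operatorname{Pic}(X_m)=\operatorname{Pic}(X_m\setminus Z)=\operatorname{Pic}(Y)=\mathbb Z.
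$$
As $X_m$ is rational, it is therefore Fano.

At the standard base point of $Y$, the weights of $S_U$ are $(\frac12,\dots,\frac12,\pm\frac12)$. Their sum $(1,\dots,1,0)$ is the weight of $\La^{m-1}U$. So $\La^2S_U\cong\La^{m-1}U$ as representations of the stabilizer. Consequently,
$$
\Hom(\La^{m-1}U,S_U)\cong S_U\otimes\La^2S_U^*\cong S_U^*.\qedhere
$$
\end{proof}

\subsection{Translations along the leaves}\label{3.2}
The fibers of $X_m\setminus Z\to Y$ are affine planes, and each section of $S^*$ defines a vector field that is constant along each of them. By Hartogs' theorem, this field extends to $X_m$. In particular, any $\varphi\in\SSS^*$ restricts to a section of $S^*$, and thus defines a vector field $\xi_\varphi$ on $X_m$.

In the language of \cite{CSS}, $\varphi$ is a parallel section of a tractor bundle on $Y$, and $\varphi|_S$ is its projection to the first homology bundle. The jets of $\varphi|_S$ can be read off from the filtration of the spin representation.

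\begin{thm}\label{thm3.2}
Let $n=\frac12m(m+3)$ and let $x\in X_m\setminus Z$.

(1) The map $\varphi\mapsto\xi_\varphi$ is injective. For $k\geq 1$, the vector fields $\xi_\varphi$ that vanish to order at least $k$ at $x$ form a space of dimension
$$
2\sum_{d\geq 2k-1}\binom{m-1}{d}.
$$

(2) Some vector field on $X_m$ vanishes to order exactly $\lfloor m/2\rfloor$ at $x$. So the first conjecture of Hwang and Mok fails for every $m\geq 6$.

(3) For every $m\geq 14$, we have $\dim\Aut(X_m)>n^2+2n$, so the second conjecture fails as well. No polynomial in the dimension bounds $\dim\Aut(X)$ for all Fano manifolds $X$ of Picard number one.
\end{thm}
\begin{proof}
(1) Let $U\in Y$ be the image of $x$. In a local trivialization of $S^*$, the coefficients of $\xi_\varphi$ are the components of $\varphi|_S$. So the order of $\xi_\varphi$ at $x$ equals the order of $\varphi|_S$ at $U$.

Write $V=U\oplus V_0\oplus E$, where $E$ is isotropic and dual to $U$, and $V_0=(U\oplus E)^\perp$ has dimension three. Then
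$$
\SSS=\bigoplus_{d=0}^{m-1}\La^dE\otimes\C^2,\qquad S_U=\La^0E\otimes\C^2.
$$
The exponential map identifies the subalgebra $\fm=(E\wedge V_0)\oplus\La^2E$ of $\mathfrak{so}(V)$ with an open neighborhood of $U$ in $Y$, and it trivializes $S$ there. In this trivialization, $\varphi|_S$ is the polynomial map
$$
\fm\to S_U^*,\qquad \nu\mapsto\sum_{j\geq 0}\frac1{j!}\,\varphi\circ\nu^j|_{S_U}.
$$
It vanishes to order at least $k$ at $0$ if and only if $\varphi$ annihilates the span $M_k$ of all $\nu^jS_U$ with $\nu\in\fm$ and $j\leq k-1$. By polarization and the Poincar\'e--Birkhoff--Witt theorem, $M_k$ is spanned by the images of $S_U$ under all products of at most $k-1$ elements of $\fm$.

Up to nonzero factors, $\La^2E$ acts on $\SSS$ by exterior multiplication. Similarly, $E\wedge V_0$ acts by exterior multiplication on the first factor and Clifford multiplication on $\C^2$. These operations raise $d$ by two and by one, respectively, and in each case their images span the whole summand of that degree. Therefore
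$$
M_k=\bigoplus_{d\leq 2k-2}\La^dE\otimes\C^2.
$$
For large $k$ we get $M_k=\SSS$, which proves injectivity. The claimed dimension is the codimension of $M_k$.

(2) The dimension in (1) is nonzero exactly if $2k\leq m$.

(3) By (1), $\dim\Aut(X_m)\geq 2^m$, which eventually exceeds every polynomial in $n$. For $m=14$ we have $n=119$, and $2^{14}=16384>14400=(n+1)^2$. Since $n+1=\frac12(m+1)(m+2)$, increasing $m$ by one multiplies $(n+1)^2$ by $(m+3)^2/(m+1)^2$. This is less than two for $m\geq 14$.
\end{proof}

\begin{remark}\label{rem3.2}
(1) The manifold $X_6$ has dimension $27$. By part (1) of the theorem, it has at least $32$ independent vector fields with a double zero at a general point. So none of the three parts of Theorem \ref{thm2.6} remains true if the spanning hypothesis is replaced by the assumption that $X$ is Fano of Picard number one.

\smallskip

(2) Any counterexample to the dimension bound has an unstable tangent bundle. Indeed, suppose that $TX$ is semistable of slope $\mu>0$. Filter the trivial bundle with fiber $H^0(X,TX)$ by the kernels of the jet maps. The $k$th graded piece is a subsheaf, say of rank $r_k$, of $S^kT^*X\otimes TX$. This bundle is semistable of slope $(1-k)\mu$. The degrees of the pieces add up to zero, so $\sum_{k\geq 2}(k-1)r_k\leq r_0\leq n$, and hence $\sum_kr_k\leq n^2+2n$. This agrees with Kanemitsu's theorem \cite{Kanemitsu} that $TX_m$ is unstable for $m\geq 4$.

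\smallskip

(3) The orders of vanishing in Theorem \ref{thm3.2} grow like $\sqrt{n/2}$, while the upper bound from \cite{Hwang} is $n$. We do not know the optimal rate of growth, nor the smallest dimension in which either conjecture fails.
\end{remark}

\end{document}
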